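# Differentiable limit sets in flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a Zariski dense subgroup of a semisimple Lie group G, with limit set Λ ≠ G/P in a flag manifold. We prove that Λ is never a C² submanifold. If Λ is C¹ and its points are pairwise in general position, as for Anosov groups, we prove that Λ is everywhere tangent to real projective spaces that can be read off the Dynkin diagram. It follows that an irreducible projective Anosov representation has a $C^{1+\varepsilon}$ limit manifold exactly when it comes from a rank one lattice or is virtually a Veronese power of a hyperconvex representation. We also extend the C¹ rigidity theorem of Glorieux and Monclair to all signatures (p,q). This settles a conjecture stated by Bogachev: it holds except for lattices of the quaternionic and octonionic hyperbolic planes.

## 1. Introduction

Glorieux and Monclair [GM] proved that an AdS quasi-Fuchsian subgroup of PO(n,2) with C¹ limit set is Fuchsian. On the other hand, Hitchin representations and strictly convex divisible domains give Zariski dense groups with C¹ limit sets. We ask, in every semisimple group, which limit sets can be differentiable and how differentiable they can be.

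Let G be a connected semisimple Lie group with trivial centre, regarded as a real algebraic group. Let X = G/P be a flag manifold. A Zariski dense subgroup Γ < G, discrete or not, has a unique minimal nonempty closed invariant set Λ ⊂ X, its *limit set* [Be1].

Two points x, y ∈ X are *in general position* if their stabilizers satisfy $\mathfrak p_x+\mathfrak p_y=\mathfrak g$. This holds for any two distinct points in the limit set of a P-Anosov group. In real rank one it holds for any two distinct points of X.

### Previous results

- **High regularity.** Edwards, Lee and Oh showed that Λ is not a proper $C^r$ submanifold, for some r depending on G. In rank one, Winter obtained r = 2, and r = 1 for SO(n,1). See [COZ, §1] for both. Zimmer [Zi] obtained r = 2 for Zariski dense projective Anosov subgroups of $\mathrm{PGL}_d(\mathbb R)$. Benoist [Be2] treated divisible convex sets, and Potrie–Sambarino [PS] treated smooth Hitchin curves.
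- **Class C¹.** Canary, Oh and Zimmer [COZ] proved that P is maximal if Γ is discrete and Λ is C¹ with points pairwise in general position.
- **Class $C^{1+\varepsilon}$.** Hyperconvex representations of groups with manifold boundary have C¹ limit sets [PSW], and even $C^{1+\varepsilon}$ limit sets [ZZ]. Zhang and Zimmer [ZZ] proved the converse for irreducible representations when the limit set is a curve, or when a certain exterior power is also irreducible. They showed that the converse fails in general.
- **Signature (p,q).** Bogachev [Bo, Conjecture 1.1] states the conjecture that the theorem of [GM] holds in PO(p,q) for all p > q ≥ 2. He proves it when q = 3 and when p is odd.

### Results

Let Σ be the restricted root system of G. A *tail* is a sequence of simple roots $\alpha_1,\dots,\alpha_k$ that generates, in this order, a subsystem of type $A_k$, and in which only $\alpha_k$ may be adjacent to simple roots outside the sequence.

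**Theorem A.** *Let Γ < G be Zariski dense. Suppose that Λ ≠ X is a C¹ submanifold of dimension k whose points are pairwise in general position. Then P is the maximal parabolic subgroup of a simple root $\alpha_1$. Moreover, there is a tail $\alpha_1,\dots,\alpha_k$ such that:*

1. *each $\alpha_i$ has multiplicity one;*
2. *the tail is not a whole component of the Dynkin diagram;*
3. *every tangent space of Λ is a G-translate of*
$$\mathfrak g_{-\alpha_1}\oplus\mathfrak g_{-\alpha_1-\alpha_2}\oplus\dots\oplus\mathfrak g_{-\alpha_1-\dots-\alpha_k}\subset\mathfrak g/\mathfrak p .$$

The tail generates a copy of $\mathfrak{sl}_{k+1}(\mathbb R)$, and the space in (3) is tangent to its orbit $\mathbb{RP}^k\subset X$.

For example, no such limit set exists if G has rank one or is complex. In the Grassmannians $\mathrm{Gr}_j(\mathbb R^d)$ with 2 ≤ j ≤ d−2, and in Lagrangian Grassmannians, only curves can occur.

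The next theorem needs neither discreteness nor general position.

**Theorem B.** *If Γ < G is Zariski dense and Λ is a C² submanifold of X, then Λ = X.*

Now let Γ be a hyperbolic group and V a real vector space of dimension d. A representation ρ: Γ → PGL(V) is *$P_j$-Anosov* if its singular values satisfy $\sigma_{j+1}/\sigma_j(\rho(\gamma))\le Ce^{-c|\gamma|}$ for some C, c > 0 [KLP, BPS]. It then has transverse, dynamics-preserving Hölder boundary maps $\xi^j,\xi^{d-j}$. For a $P_1$-Anosov representation ρ we use three terms.

- It is *m-hyperconvex* if it is $P_m$-Anosov and the sum $\xi^1(x)+\xi^1(z)+\xi^{d-m}(y)$ is direct for all distinct x, y, z ∈ ∂Γ.
- Its *n-th Veronese power* is the subrepresentation of $\mathrm{Sym}^n\rho$ spanned by the n-th powers of the lines $\xi^1(x)$.
- It is *homogeneous* if the identity component G of its Zariski closure is simple of real rank one and ρ(Γ) ∩ G is a uniform lattice in G.

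**Theorem C.** *Let ρ: Γ → PGL(V) be irreducible and $P_1$-Anosov, where ∂Γ is a manifold of dimension k ≥ 1. Put $\Lambda=\xi^1(\partial\Gamma)$.*

1. *Λ is a C² submanifold if and only if ρ is homogeneous.*
2. *Λ is a $C^{1+\varepsilon}$ submanifold for some ε > 0 if and only if either ρ is homogeneous, or on a finite index subgroup ρ is a Veronese power of a (k+1)-hyperconvex representation.*

*Moreover, every Anosov subgroup of a semisimple group, Zariski dense or not, whose limit set is a C² submanifold of positive dimension is virtually isomorphic to a uniform lattice in a simple group of rank one.*

Finally we return to the setting of [GM]. A subgroup Γ < PO(p,q) is *$\mathbb H^{p,q-1}$-convex cocompact* if and only if it is $P_1$-Anosov with *negative* limit set [DGK1; DGK2, Theorem 1.24]. Negative means that Λ lifts to a set of null rays whose pairwise inner products are negative.

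**Theorem D.** *Let p, q ≥ 2. Let Γ < PO(p,q) be $\mathbb H^{p,q-1}$-convex cocompact, with limit set Λ a C¹ sphere of dimension p−1. Then the span V of Λ is nondegenerate, of signature (p,r) for some r ≤ q, and exactly one of the following holds.*

**(a)** *r = 1. That is, Γ is Fuchsian: it preserves a totally geodesic $\mathbb H^p$.*

**(b)** *Γ is virtually a uniform lattice in the isometry group of the hyperbolic n-space over $\mathbb F$, with n ≥ 2, and V is the representation on traceless Hermitian operators of $\mathbb F^{n,1}$:*

| $\mathbb F$ | reals | complex numbers | quaternions | octonions (n = 2) |
|---|---|---|---|---|
| (p,r) | (n, n(n+1)/2) | (2n, n²) | (4n, 2n²−n) | (16, 10) |

**(c)** *r > p, the Zariski closure of Γ in PO(V) contains the identity component, every tangent space of Λ is totally isotropic, and Λ is not C².*

*All the cases in (b) occur, with analytic limit sets. Case (c) occurs for every p, with suitable q.*

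For q = 2 only (a) is possible, which is the theorem of [GM]. The only entries of the table with r < p are (8,6) and (16,10). Hence:

**Corollary.** *Conjecture 1.1 of [Bo] is true except when p = 8 and q ∈ {6,7}, or p = 16 and 10 ≤ q ≤ 15. In these signatures it is false, and the counterexamples are exactly the groups of type (b) attached to the quaternionic and octonionic hyperbolic planes.*

### Method

As in [GM] and [Zi], we start from the action of a loxodromic element on the tangent space at its attracting point. We show that all tangent spaces of Λ lie in one closed G-orbit. Thus Λ and all its G-translates solve one first order system of differential equations.

The main new step is Proposition 4.2. If a certain projection of this system implied a Hamilton–Jacobi equation, the moment map would be constant along its characteristics, contradicting general position. The involutivity theorem of Kashiwara and Schapira makes this argument valid for C¹ solutions. Root combinatorics and elliptic regularity then give Theorem A.

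## 2. Tangent spaces

Write $\mathfrak g=\mathfrak g_0\oplus\bigoplus_{\beta\in\Sigma}\mathfrak g_\beta$, with $\mathfrak g_0=\mathfrak m\oplus\mathfrak a$ and simple roots Π. Let $P_{\min}=MAN$ be the minimal parabolic subgroup. We write β′ ≤ β if β−β′ is a nonnegative combination of simple roots.

We use the following standard facts. The first three come from the representation theory of $\mathfrak{sl}_2$.

- **(R1)** $[\mathfrak g_0,Z]=\mathfrak g_\beta$ for every nonzero $Z\in\mathfrak g_\beta$.
- **(R2)** $[\mathfrak g_\beta,\mathfrak g_{\beta'}]\neq0$ if β+β′ ∈ Σ.
- **(R3)** If (β,β′) < 0 and $0\ne Z\in\mathfrak g_{\beta'}$, then ad Z is injective on $\mathfrak g_\beta$.
- **(R4)** Positive roots β′ < β are joined by an increasing chain of roots whose successive differences are simple.

Let $P=P_\theta$ with θ ⊂ Π. Let $\Sigma_\theta$ be the set of positive roots whose support meets θ, and put $\Sigma_L^+=\Sigma^+\setminus\Sigma_\theta$. The tangent space at the base point o ∈ X is identified with
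$$\mathfrak n^-=\bigoplus_{\beta\in\Sigma_\theta}\mathfrak g_{-\beta}.$$
We identify $N^-=\exp\mathfrak n^-$ with the Zariski open cell $N^-o$. For $S\subset\Sigma_\theta$ put $T_S=\bigoplus_{\beta\in S}\mathfrak g_{-\beta}$. Call S a *lower set* if it contains every root of $\Sigma_\theta$ that lies below one of its elements.

Let Γ < G be Zariski dense. It contains a loxodromic element [BL]. After conjugating Γ, we may take this element to be
$$\gamma_0=m\exp H,\qquad m\in M,\quad H\text{ in the open Weyl chamber}.$$
It contracts $N^-o$ to o, and o ∈ Λ.

By minimality, finitely many translates of any nonempty open subset of Λ cover Λ. Therefore **every nonempty open subset of Λ is Zariski dense in X**. In particular $\Lambda\cap N^-o$ is dense in Λ.

**Lemma 2.1.** *Let W be a finite-dimensional real representation of G, and let τ: Λ → ℙ(W) be continuous and Γ-equivariant. Then $P_{\min}$ fixes τ(o).*

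*Proof.* The span of τ(Λ) is Γ-invariant, hence G-invariant, so we may assume that it is W. Let $W_+$ be the eigenspace of the largest eigenvalue of H. It is $P_{\min}$-invariant. Let pr be the projection onto $W_+$ along the other eigenspaces.

Choose $n_i\to\infty$ with $m^{n_i}\to e$. If $x\in\Lambda\cap N^-o$ and pr τ(x) ≠ 0, then
$$\tau(o)=\lim\tau(\gamma_0^{n_i}x)=\lim\gamma_0^{n_i}\tau(x)=\mathrm{pr}\,\tau(x).$$
The lines τ(x) with $x\in\Lambda\cap N^-o$ span W. Hence $W_+=\tau(o)$. ∎

**Lemma 2.2.** *If Λ is a C¹ submanifold, then $T_o\Lambda$ is $P_{\min}$-invariant and equals $T_S$ for a lower set S. Every pair $(x,T_x\Lambda)$ is a G-translate of $(o,T_S)$.*

*Proof.* View elements of $\mathfrak g$ as vector fields on X. Apply Lemma 2.1 to the Plücker point of the subspace $\{Z\in\mathfrak g: Z(x)\in T_x\Lambda\}$. This shows that $T_o\Lambda$ is $P_{\min}$-invariant. By (R1) it is a sum $T_S$ of root spaces, and by (R2) and (R4) S is a lower set.

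The G-orbit of $(o,T_S)$ is compact, since the stabilizer contains $P_{\min}$. This orbit contains $(x,T_x\Lambda)$ for x in the dense set Γo, hence for all x ∈ Λ. ∎

From now on $T=T_S$, and Q denotes the stabilizer of (o,T). Since $P_{\min}\subset Q\subset P$, it is a standard parabolic subgroup. The *Gauss map* $x\mapsto(x,T_x\Lambda)$ is a Γ-equivariant section of G/Q → X over Λ.

We also use the following consequence of Stokes' theorem.

- **(St)** If a smooth 1-form restricts to zero on a C¹ submanifold, so does its exterior derivative.

## 3. Proof of Theorem B

Suppose that Λ is C². The image Λ′ of the Gauss map is then a C¹ submanifold of G/Q. It is closed and minimal, so it is the limit set of Γ in G/Q.

By Lemma 2.2, the tangent space T′ of Λ′ at the base point is a $P_{\min}$-invariant sum of root spaces. It projects isomorphically and A-equivariantly onto $T_S$. Therefore $T'=\mathfrak h/\mathfrak q$, where $\mathfrak h=T_S+\mathfrak q$.

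The standard Levi subgroup of Q lies in that of P, so it preserves $\mathfrak n^-$. It also preserves $T_S+\mathfrak p$. Hence it preserves their intersection $T_S$. This Levi subgroup and $P_{\min}$ generate Q, so $\mathfrak h$ is Q-invariant.

Thus $\mathfrak h/\mathfrak q$ defines a G-invariant distribution on G/Q. By Lemma 2.2 it equals TΛ′ along Λ′. By (St) it is involutive at the base point, so $\mathfrak h$ is a subalgebra. It is then the Lie algebra of a parabolic subgroup Q′ ⊃ Q.

The projection Λ′ → G/Q′ has zero derivative, so its image is finite. The image is also Zariski dense, so Q′ = G. It follows that $T_S+\mathfrak p=\mathfrak g$. Hence Λ is open and closed in X, and Λ = X. ∎

## 4. Proof of Theorem A

Assume the hypotheses of Theorem A. Since Λ is neither finite nor open, $\emptyset\ne S\ne\Sigma_\theta$. Call a root *addable* if it is a minimal element of $\Sigma_\theta\setminus S$.

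### 4.1. Characteristics and general position

**Theorem 4.1 (Kashiwara–Schapira).** *Let $\mathcal Z$ be a C¹ submanifold of a smooth manifold $\mathcal M$, and let ζ be a point of its conormal bundle. Let h be a smooth function, defined near ζ in $T^*\mathcal M$, that vanishes on the conormal bundle. Then the Hamiltonian trajectory of h through ζ stays in the conormal bundle for small time.*

Indeed, the conormal bundle is locally the microsupport of the constant sheaf on $\mathcal Z$, since microsupports depend only on the C¹ structure [KS, §5.1 and Proposition 5.3.2]. Microsupports are involutive [KS, Theorem 6.5.4], and involutive sets have the stated property [KS, Proposition 6.5.2].

**Proposition 4.2.** *If ν is addable and β ∈ S, then $\nu-\beta\in\Sigma_L^+$.*

*Proof.* **The projection.** The set S ∪ {ν} is a lower set. So the sum $\mathfrak n'$ of the remaining root spaces of $\mathfrak n^-$ is normalized by MA and by all negative root spaces. Let
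$$\pi:N^-\to Y=N^-/\exp\mathfrak n',\qquad \mathfrak y=\mathrm{Lie}(Y)\cong T\oplus\mathfrak g_{-\nu}.$$
Put $U=\exp\bigoplus_{\eta\in\Sigma_L^+}\mathfrak g_{-\eta}$ and B = MAU. The group B acts on Y by automorphisms. Trivialize TY and $T^*Y$ by left translations.

Fix a nonzero covector $\eta_0$ in the annihilator $T^\perp=(\mathfrak g_{-\nu})^*\subset\mathfrak y^*$. Let $\mathcal O\subset\mathfrak y^*$ be the germ at $\eta_0$ of its orbit under a small neighbourhood of the identity in B. This is a germ of a smooth submanifold.

Take (g,x) ∈ G × Λ near (e,o). The orbit map $N^-U\to G/Q$ is a submersion at the identity. So Lemma 2.2 gives
$$g\cdot(x,T_x\Lambda)=nu\cdot(o,T)$$
with $n\in N^-$ and u ∈ U close to e. In the left trivialization this says
$$d\pi(g\,T_x\Lambda)=\mathrm{Ad}(u)T\subset\mathfrak y.\tag{1}$$
The annihilator of this space is $u\cdot T^\perp$. By (R1), the orbit map of MA through $\eta_0$ is a submersion to $T^\perp$. Hence every covector near $\eta_0$ that annihilates $d\pi(g\,T_x\Lambda)$ lies in $\mathcal O$.

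**Claim: $\mathcal O$ is open in $\mathfrak y^*$.** Suppose not. Then there is a smooth function h near $\eta_0$ that vanishes on $\mathcal O$ and has $dh(\eta_0)\neq0$. Regard h as a left-invariant function on an open subset of $T^*Y$. Pull it back to $T^*G\times T^*Y$.

The map (g,x) ↦ (g, π(gx)) is a C¹ immersion at (e,o). It therefore sends a small neighbourhood of (e,o) in G × Λ onto a C¹ submanifold $\mathcal Z\subset G\times Y$.

If (μ,η) is conormal to $\mathcal Z$ at (g, π(gx)), then η annihilates $d\pi(g\,T_x\Lambda)$. When g = e, the remaining conormal condition is
$$\mu(Z)=-\eta\big(d\pi(Z(x))\big)\quad\text{for all }Z\in\mathfrak g.\tag{2}$$
In particular, μ then vanishes on $\mathfrak p_x$.

Let $\zeta=(\mu_0,\eta_0)$ be the conormal vector at (e, π(o)) determined by (2). We have $\mu_0\ne0$, because $Z\mapsto d\pi(Z(o))$ is onto. We showed above that h vanishes on the conormal bundle near ζ. By Theorem 4.1, the trajectory of h through ζ stays in that bundle.

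The function h does not depend on the $T^*G$ variables, so g = e and $\mu=\mu_0$ along the trajectory. Its base point in Y has initial velocity $dh(\eta_0)\neq0$. We therefore obtain a point x ∈ Λ, different from o, such that $\mu_0$ vanishes on $\mathfrak p_x$. It also vanishes on $\mathfrak p_o$. This contradicts $\mathfrak p_o+\mathfrak p_x=\mathfrak g$ and proves the claim.

The claim gives $\mathrm{Lie}(B)\cdot\eta_0=\mathfrak y^*$. The weights of the left side lie in $\{\nu\}\cup(\nu-\Sigma_L^+)$. The weights of the right side are S ∪ {ν}. ∎

**Lemma 4.3.** *The set θ consists of one root α. All roots in S and all addable roots have α-coefficient 1. If β, β′ ∈ S, possibly equal, then β+β′ is not a root.*

*Proof.* The nonempty lower set S contains some α ∈ θ. By Proposition 4.2, all addable roots, and then all roots in S, have the same θ-coefficients as α. Any other element of θ would be in S or addable. So θ = {α}.

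Grade $\mathfrak n^-$ by the α-coefficient, and write the left Maurer–Cartan form of $N^-$ as $\omega_1+\omega_2+\cdots$. The degree one subspace of $\mathfrak g/\mathfrak p$ is P-invariant and contains T. By Lemma 2.2, $\omega_2$ therefore vanishes on $\Lambda\cap N^-$. By (St), so does $d\omega_2=-\frac12[\omega_1,\omega_1]$. Thus [T,T] = 0, and (R2) gives the last assertion. ∎

### 4.2. The set S comes from a tail

By Lemma 4.3, 2α is not a root, so α alone is a tail. For a tail $\alpha=\alpha_1,\dots,\alpha_j$ put $\beta_i=\alpha_1+\dots+\alpha_i$. Choose a longest such tail with $\beta_j\in S$. Let Δ be the set of simple roots outside the tail that are adjacent to $\alpha_j$.

Each $\beta_j+\delta$ with δ ∈ Δ is a root. Since roots have connected support,
$$\text{every root of }\Sigma_\theta\setminus\{\beta_1,\dots,\beta_j\}\text{ is}\ \ge\beta_j+\delta\text{ for some }\delta\in\Delta.\tag{3}$$

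**Proposition 4.4.** $S=\{\beta_1,\dots,\beta_j\}$, *and* Δ ≠ ∅.

*Proof.* The second assertion follows from the first, from (3), and from $S\ne\Sigma_\theta$. For the first, by (3) it suffices to rule out $\beta_j+\delta\in S$ with δ ∈ Δ. Suppose that this happens.

Then $\beta_j+\delta'\in S$ for every δ′ ∈ Δ. Otherwise $\beta_j+\delta'$ would be addable, and Proposition 4.2 would make δ′−δ a root.

So for every δ ∈ Δ, Lemma 4.3 shows that neither $2\beta_j+\delta$ nor $2(\beta_j+\delta)$ is a root. The first fact gives $\langle\delta,\alpha_j^\vee\rangle=\langle\delta,\beta_j^\vee\rangle=-1$, and hence |δ| ≤ |α|. Reflecting the second in $\beta_j$ gives 2δ ∉ Σ.

If Δ consisted of a single root of length |α|, we could lengthen the tail. So one of the following holds.

- (i) Some δ ∈ Δ is shorter than α. Put δ′ = δ.
- (ii) Δ contains two distinct roots δ, δ′ of length |α|.

In both cases $\kappa=\beta_j+\delta+\delta'$ is a root and δ+δ′ is not. The roots of $\Sigma_\theta$ strictly below κ are the $\beta_i$, $\beta_j+\delta$ and $\beta_j+\delta'$, and all of them lie in S. The root κ is not addable, because $\kappa-\beta_j$ is not a root. Hence κ ∈ S.

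In type $G_2$ the sum (α+δ)+κ = 2α+3δ is a root, contradicting Lemma 4.3. In the other types, direct computation gives
$$|\kappa|=|\beta_j|=|\alpha|,\qquad(\kappa,\beta_j)=0 .$$
Fix an addable root ν. There are two cases.

*Case 1: α has maximal length in its irreducible component of Σ.* Let β ∈ S have length |α|. Since ν−β is a root, |ν−β| ≤ |β|, so (ν,β) > 0. Since ν ≠ β and |ν| ≤ |β|, it follows that
$$\langle\nu,\beta^\vee\rangle=1.\tag{4}$$
Apply this to $\beta_j$ and κ. Then
$$\nu'=-s_\kappa s_{\beta_j}\nu=\beta_j+\kappa-\nu$$
is a root with α-coefficient 1. It lies below $\beta_j$, because ν > κ. So ν′ is one of the $\beta_i$, and |ν| = |ν′| = |α|. But now
$$(\nu,\nu')=\tfrac12|\alpha|^2+\tfrac12|\alpha|^2-|\nu|^2=0,$$
which contradicts (4) for β = ν′.

*Case 2: α does not have maximal length.* In situation (i) there would be three root lengths. The type would be $BC_n$ and 2δ would be a root, which we excluded. So we are in situation (ii).

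The Dynkin diagram of the component is a path, so j = 1. It has three consecutive simple roots of the same nonmaximal length, so the type is $C_n$ or $BC_n$. In standard coordinates, $\alpha=e_a-e_{a+1}$ and $\kappa=e_{a-1}-e_{a+2}$.

The root ν has α-coefficient 1, so $\nu=e_b+v$ with b ≤ a and $v\in\{0\}\cup\{\pm e_c:c>a\}$. The inequality ν > κ forces b < a and $v\ne-e_{a+1}$. Then ν−α has at least three nonzero coordinates and is not a root. This contradicts Proposition 4.2. ∎

### 4.3. Multiplicity one

The roots $\alpha_i$ and $\beta_i$ are conjugate under the Weyl group, so they have a common multiplicity. Suppose that it is at least 2.

Choose δ ∈ Δ. The root $\nu=\beta_j+\delta$ is addable, and we use the notation from the proof of Proposition 4.2. By Lemma 4.3 the group Y is abelian, so we identify it with $T\oplus\mathfrak g_{-\nu}$. The map π sends a neighbourhood of o in Λ onto the graph of a C¹ germ $f:(T,0)\to(\mathfrak g_{-\nu},0)$. By (1), the graph of df at each point is Ad(u)T for some u ∈ U.

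Write $u=\exp(W)u_0$, where $u_0$ involves only roots supported in the tail and W involves only the other roots. The element $u_0$ preserves T. For $t=\sum t_i$ with $t_i\in\mathfrak g_{-\beta_i}$, comparing weights gives
$$\mathrm{Ad}(\exp W)\,t\equiv t+\sum_i[W_i,t_i]\pmod{\mathfrak n'},$$
where $W_i$ is the component of W in $\mathfrak g_{\beta_i-\nu}$. Hence df takes values in the linear space
$$\mathcal A=\Big\{t\mapsto\sum_i[W_i,t_i]\ :\ W_i\in\mathfrak g_{\beta_i-\nu}\Big\}\subset\mathrm{Hom}(T,\mathfrak g_{-\nu}).$$

The roots $\beta_i$ and $\nu-\beta_i$ have disjoint adjacent supports, so $(\beta_i,\nu-\beta_i)<0$. By (R3), ad $W_i$ is injective on $\mathfrak g_{-\beta_i}$ whenever $W_i\ne0$. Thus $\mathcal A$ contains no map of rank one.

Choose Euclidean structures, and let pr be the orthogonal projection onto $\mathcal A^\perp$. Then f is a weak solution of the constant coefficient system div(pr df) = 0. This system is elliptic: the quadratic form of its symbol at ζ ≠ 0 is $v\mapsto|\mathrm{pr}(\zeta\otimes v)|^2$, which is positive definite. So f is smooth.

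The element $\gamma_0$ acts on T and on $\mathfrak g_{-\nu}$ by linear contractions, and $f=\gamma_0^{-n}\circ f\circ\gamma_0^n$ on a small ball. On that ball,
$$\sup\|D^\ell f\|\le\|\gamma_0^{-n}|_{\mathfrak g_{-\nu}}\|\;\|\gamma_0^n|_T\|^\ell\;\sup\|D^\ell f\| .$$
For large ℓ the right side tends to 0 as n → ∞. So f is a polynomial, and a neighbourhood of o in Λ lies in a proper algebraic subset of X. This is impossible.

The multiplicity is therefore one, and j = dim T = k. Together with Lemmas 2.2 and 4.3 and Proposition 4.4, this proves Theorem A. ∎

## 5. Proof of Theorem C

Let G be the identity component of the Zariski closure of ρ(Γ). It is semisimple without compact factors, and it acts irreducibly and proximally on V [BCLS, Lemma 2.19; GW, Lemma 5.12]. Its centre is trivial by Schur's lemma and proximality. Passing to a finite index subgroup, assume that ρ(Γ) ⊂ G.

Let χ be the highest restricted weight of V, and let X = G/P ⊂ ℙ(V) be the orbit of the highest weight line. Then Λ is the limit set in X. The representation into G is P-Anosov [GW, Proposition 4.3], so the points of Λ are pairwise in general position. We write $\gamma_0^\pm\in\partial\Gamma$ for the attracting and repelling points of $\gamma_0$.

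**Lemma 5.1.** *Λ = X if and only if ρ is homogeneous.*

*Proof.* Lattices have full limit set. Conversely, suppose that Λ = X. The hyperplane $\xi^{d-1}(\gamma_0^-)$ is the sum of the weight spaces other than that of χ. It contains the point w·o ∈ X for every Weyl group element w with wχ ≠ χ. By transversality it contains only one point of Λ.

So the Weyl orbit of χ has two elements, necessarily ±χ. This orbit spans $\mathfrak a^*$, since the representation is faithful. Thus G is simple of rank one. An Anosov subgroup of such a group is convex cocompact, and a convex cocompact group with full limit set is a uniform lattice. ∎

Part (1) now follows from Theorem B. The "if" direction of part (2) follows from Lemma 5.1 and from [ZZ, Theorem 1.1], which states that a (k+1)-hyperconvex representation has a $C^{1+\varepsilon}$ limit set when ∂Γ is a k-manifold.

For the other direction, suppose that Λ ≠ X is $C^{1+\varepsilon}$. Theorem A applies, and we keep the notation α, $\beta_i$, Δ.

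**Step 1: extracting a Veronese root.** Let $\omega\in\mathfrak a^*$ satisfy $\langle\omega,\alpha^\vee\rangle=1$ and be orthogonal to the other simple roots.

Extend $\mathfrak a$ to a Cartan subalgebra $\mathfrak a\oplus\mathfrak t$ with $\mathfrak t\subset\mathfrak m$. Since $\dim\mathfrak g_\alpha=1$, exactly one root of $\mathfrak g_{\mathbb C}$ restricts to α. It vanishes on $\mathfrak t$ and is simple for a compatible order. The extension of ω by zero is the corresponding fundamental weight. In the associated representation, the highest restricted weight space is a line with trivial $\mathfrak m$-action. Hence this representation is the complexification of a real, irreducible, proximal representation $V_0$ (see [Ti]).

The group G acts on $\mathbb P(V_0)$. Let $\rho_0$ be the resulting representation of Γ, and let $v\in V_0$ be a highest weight vector. Since $P=P_\alpha$, we have χ = nω for an integer n ≥ 1. Thus V is the submodule of $\mathrm{Sym}^nV_0$ generated by $v^n$. So $\rho_0$ is $P_1$-Anosov, and ρ is its n-th Veronese power. From now on we view Λ ⊂ X inside $\mathbb P(V_0)$, and d and ξ refer to $\rho_0$.

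The space E = ℝv ⊕ T·v is the standard module of the copy of $\mathfrak{sl}_{k+1}(\mathbb R)$ generated by the tail. Its weights are $\omega,\omega-\beta_1,\dots,\omega-\beta_k$. The module $V_0$ is generated from v by $\mathfrak n^-$. So by (3), every weight of $V_0/E$ is at most $\omega-\beta_k-\delta$ for some δ ∈ Δ. Writing μ for the Cartan projection, we obtain
$$\log\frac{\sigma_{k+1}}{\sigma_{k+2}}(g|_{V_0})\ge\min_{\delta\in\Delta}\delta(\mu(g))\qquad(g\in G).\tag{5}$$

**Step 2: $\rho_0$ is $P_{k+1}$-Anosov.** We use the principle that a spanning Hölder boundary map forces a singular value gap; compare Tsouvalas [Ts].

Let δ ∈ Δ. By (R2), $\mathfrak g_{-\delta}$ does not preserve T, so $Q\subset P_\delta$. Embed $G/P_\delta$ in $\mathbb P(V_\delta)$ by a Tits representation [Ti], in which $\log\sigma_1/\sigma_2=\delta\circ\mu$. The Gauss map is Hölder. It therefore gives an equivariant map $\varphi:\partial\Gamma\to\mathbb P(V_\delta)$ that is Hölder for a visual metric. The image of φ spans $V_\delta$.

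Since ∂Γ is perfect, there are disjoint finite sets $F_1,F_2\subset\partial\Gamma$ such that each $\varphi(F_i)$ spans $V_\delta$. Fix a radius so small that no ball of that radius meets both sets. Each γ ∈ Γ maps the complement of some such ball to a set of diameter at most $Ce^{-c|\gamma|}$. So, for i = 1 or i = 2,
$$\operatorname{diam}\gamma\varphi(F_i)\le C'e^{-c'|\gamma|}.$$

Let w, w′ range over unit vectors representing the points of $\varphi(F_i)$. The vectors w∧w′ span $\wedge^2V_\delta$. Hence, for a constant c″ > 0,
$$\operatorname{diam}\gamma\varphi(F_i)\ge\max_{w,w'}\frac{\|\gamma w\wedge\gamma w'\|}{\sigma_1(\gamma)^2}\ge c''\,\frac{\sigma_2(\gamma)}{\sigma_1(\gamma)},$$
where the singular values are taken in $V_\delta$. Thus δ(μ(ρ(γ))) grows at least linearly in |γ|. By (5), $\rho_0$ is $P_{k+1}$-Anosov.

**Step 3: hyperconvexity.** Identify ∂Γ with Λ. We have $\xi^{k+1}(\gamma_0^+)=E$, and ℙ(E) is the projective tangent space of Λ at o. By equivariance and continuity, $\mathbb P(\xi^{k+1}(x))$ is the projective tangent space at every x.

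Transversality now shows that for each y the linear projection
$$\pi_y:\Lambda\setminus\{y\}\to\mathbb P\big(V_0/\xi^{d-k-1}(y)\big)\cong\mathbb{RP}^k$$
is a local diffeomorphism. Hyperconvexity says exactly that every $\pi_y$ is injective.

For $y=\gamma_0^-$, the map $\pi_y$ is $\gamma_0$-equivariant. A power of $\gamma_0$ moves any two points of Λ∖{y} into a neighbourhood of o on which $\pi_y$ is injective. So $\pi_y$ is injective. The same then holds for every y in the dense orbit $\Gamma\gamma_0^-$.

On the other hand, the set of y for which $\pi_y$ is not injective is open. Indeed, suppose that $\pi_y(x)=\pi_y(z)$ with x ≠ z, and take disjoint small neighbourhoods of x and z. By the inverse function theorem, their images under $\pi_{y'}$ still overlap for y′ near y. This open set misses a dense set, so it is empty. This proves part (2).

**Step 4: reducible representations.** Every Anosov subgroup becomes $P_1$-Anosov under a suitable linear representation, which embeds the flag manifold smoothly in projective space [GW, Proposition 4.3]. So let ρ be any $P_1$-Anosov representation of a non-elementary group. Put
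$$V'=\operatorname{span}\Lambda,\qquad V''=V'\cap\bigcap_{y\in\partial\Gamma}\xi^{d-1}(y).$$

An invariant subspace of V′ that is not contained in V″ contains a vector outside some $\xi^{d-1}(\gamma^-)$. It then contains $\xi^1(\gamma^+)$, and hence all of Λ. So V′/V″ is irreducible. The boundary maps descend to transverse maps, so the representation on V′/V″ is $P_1$-Anosov [GW, Proposition 4.10].

By transversality, the projection Λ → ℙ(V′/V″) is injective. If Λ is C², the set where this projection has maximal rank is open and invariant, so the rank is constant. An injective map of constant rank is an immersion. The new limit set is therefore C². Part (1) gives the last assertion of Theorem C, since Anosov representations have finite kernel. ∎

## 6. Proof of Theorem D

**The span.** The negative lift of Λ is continuous, because its sign is determined locally by pairing with a fixed vector. Write V as an orthogonal sum $V^+\oplus V^-$, with $V^+$ positive definite and $V^-$ negative semidefinite.

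A lifted vector $x=x^++x^-$ has $x^+\ne0$, since otherwise it would be orthogonal to all of V. Normalize so that $|x^+|=1$. If $x^+=y^+$, then $\langle x,y\rangle=-\frac12\langle x-y,x-y\rangle\ge0$, so x = y by negativity. Thus $\Lambda\cong S^{p-1}$ embeds in the unit sphere of $V^+$, which forces $\dim V^+=p$.

It follows that $V^\perp$ is negative definite. So V is nondegenerate, of signature (p,r). The boundary hyperplanes are $\xi^1(y)^\perp$, so Step 4 of §5 shows that the action on V is irreducible and $P_1$-Anosov. Define G, X and χ as in §5.

**The case Λ = X.** By Lemma 5.1, Γ is virtually a uniform lattice in G. Here G is the connected isometry group of the hyperbolic n-space over some $\mathbb F$, with n ≥ 2. Let α be its simple root and β ∈ {α, 2α} its highest root.

The connected lift of G to SO(V) preserves the negative lift of Λ. Averaging a lifted vector over a maximal compact subgroup gives a fixed vector, which is nonzero by negativity. By the Cartan–Helgason theorem [He, Chapter V, Theorem 4.1], χ = ℓβ for an integer ℓ ≥ 1, and χ determines V.

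Suppose that χ−β ≥ 2α. For a highest weight vector v, the space $\mathfrak g\cdot v$ has dimension dim X + 1 = p, and all its weights are at least 2α. The α-string from χ to −χ shows that α is also a weight of V. So the sum of the positive weight spaces has dimension greater than p. This sum is totally isotropic, which is impossible in signature (p,r).

Therefore ℓ ≤ 2 if $\mathbb F=\mathbb R$, and ℓ = 1 otherwise. The real case with ℓ = 1 is the standard representation, which gives (a). The remaining cases have χ = 2α. This is the highest weight of the traceless Hermitian operators, which gives (b). The invariant form is unique up to a scalar, and negativity fixes its sign. Its signature is computed below.

**The case Λ ≠ X.** Theorem A applies with k = p−1. The group G is simple, because it acts faithfully on X and P is maximal. Its real rank is at least k+1 = p, by Theorem A(2).

The real rank of $\mathfrak{so}(p,r)$ is min(p,r). So r ≥ p, and $\mathfrak a$ is a Cartan subspace of $\mathfrak{so}(V)$. The nonzero weights of V are then $\pm e_1,\dots,\pm e_p$, each of multiplicity one. Let $V_1$ be the sum of their weight spaces, and let $V_2=V_1^\perp$.

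The system Σ is irreducible of rank p and is contained in $\{\pm e_i\pm e_j,\ \pm e_i\}$. Such a subsystem is $B_p$ or $D_p$, so it contains all the roots $\pm e_i\pm e_j$. Their root spaces in $\mathfrak{so}(V)$ are lines, so $\mathfrak g\supset\mathfrak{so}(V_1)$. Decomposing under $\mathfrak{so}(V_1)$ gives
$$\mathfrak g=\mathfrak{so}(V_1)\oplus(V_1\otimes V_3)\oplus(\mathfrak g\cap\mathfrak{so}(V_2))$$
for a subspace $V_3\subset V_2$. The space $V_1\oplus V_3$ is $\mathfrak g$-invariant, so irreducibility gives $V_3=V_2$. Taking brackets yields $\mathfrak g=\mathfrak{so}(V)$.

With the standard numbering, $\chi=e_1$ and $\alpha=e_1-e_2$. If r = p, then Σ = $D_p$, and p ≥ 3 by simplicity. In that diagram a tail starting at α has length at most p−2, whereas k = p−1. Hence r > p, the type is $B_p$, and the tail is $e_1-e_2,\dots,e_{p-1}-e_p$.

The projective tangent space of Λ at o is then spanned by the weight spaces of $e_1,\dots,e_p$, so it is totally isotropic. By Theorem A(3), so is every tangent space. By Theorem B, Λ is not C². This is (c).

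**Existence of (b).** Convex cocompact groups obtained from linear representations of rank one groups go back to [DGK1]. Give the traceless Hermitian operators of $\mathbb F^{n,1}$ the invariant form −Re tr(xy). For the octonions, use the exceptional Jordan algebra with automorphism group $F_{4(-20)}$.

Decompose the operators into blocks according to $\mathbb F^n\oplus\mathbb F$. The form is positive definite on the off-diagonal part, of dimension $n\dim_{\mathbb R}\mathbb F$. It is negative definite on the block diagonal part, of dimension $n+\binom n2\dim_{\mathbb R}\mathbb F$. This gives the table.

The representation is proximal, so a uniform lattice is $P_1$-Anosov. Its limit set is the closed orbit, an analytic sphere of dimension p−1. This orbit lifts to the orbit of the ray through $vv^*$, where v is a real null vector. The group is transitive on pairs of distinct boundary points. So negativity follows from the identity
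$$-\operatorname{tr}(vv^*ww^*)=-(v^*w)^2<0$$
for independent real null vectors v and w.

**Existence of (c).** Take a closed hyperbolic p-manifold containing an embedded two-sided totally geodesic hypersurface [JM]. Let its fundamental group act on $W\oplus\mathbb R^{0,1}$, where W is the real representation in (b) and the action on the second summand is trivial. This action is convex cocompact. It is also p-hyperconvex, because the maps $\pi_y$ are stereographic projections. Both properties are open [DGK2, ZZ].

The hypersurface group fixes pointwise a negative definite plane, spanned by $\mathbb R^{0,1}$ and a line of W. Bend the representation along the hypersurface by a small nontrivial rotation R of this plane, as in [JM]. The new limit set is C¹ by [ZZ]. Its span contains W and RW, which are spanned by the limit sets of two adjacent pieces in the universal cover.

So r = p(p+1)/2 + 1. This exceeds every value of r allowed in (a) and (b), so the group is of type (c). ∎
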